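\documentclass[10pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newenvironment{pf}{\medskip\noindent{{\em Proof: }}}{\qed\medskip}
\numberwithin{equation}{section}

\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Ord}{\mathrm{ord}}
\newcommand{\Div}{\mathrm{div}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}

\title{Stable reduction of curves and wild ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
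Let $X$ be a curve of genus $g\geq 2$ over the fraction field $K$ of a strictly henselian discrete valuation ring, and let $L/K$ be the minimal extension over which $X$ has stable reduction. When $L/K$ is tame, a theorem of Halle determines $L$ from the minimal model of $X$ with strict normal crossings. We remove the tameness hypothesis, and allow the residue field to be imperfect. Without extending the base, we perform an explicit sequence of blow-ups governed by a sheaf of Wronskians. We show that $L$ is generated by the conjugates of the constant fields of certain components of the new model, which are selected by an intersection number. The least common multiple of their multiplicities is $[L:K]$ up to a power of the residue characteristic. If the residue field is algebraically closed, it lies between the exponent and the order of $\Gal(L/K)$, and each of the multiplicities is $O(g^3)$. This order of growth is optimal.
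\end{abstract}

\maketitle

\section{Introduction}

We start from the stable reduction theorem, in the form that provides a smallest extension (see Proposition \ref{minimal}).

\begin{thm}[Deligne--Mumford, \cite{DM}]
Let $K$ be the fraction field of a strictly henselian discrete valuation ring, and let $X/K$ be a smooth, projective, geometrically connected curve of genus at least two. There is a finite Galois extension $L/K$ such that $X$ has stable reduction over a finite separable extension $K'$ if and only if $L\subset K'$.
\end{thm}

One would like to find $L$ from a model of $X$ over the original base. Assume for the moment that the residue field is algebraically closed. A component of the special fiber of the minimal model with strict normal crossings is called \emph{principal} if it has positive genus or meets the other components in at least three points. By Saito's criterion \cite{Saito}, $L/K$ is tame precisely when the principal multiplicities are prime to the residue characteristic. Halle proved that $[L:K]$ is then the least common multiple of these multiplicities (\cite{Halle}, Theorems 7.1 and 7.5), extending a result of Xiao in characteristic zero \cite{Xiao}. This determines $L$, since a tame extension is determined by its degree.

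In the wild case, Halle's number need not divide $[L:K]$, nor be divisible by it. The relation between the two has been studied in \cite{Lorenzini}, \cite{HN} and \cite{OT}. The work closest to ours is that of Fantini and Turchetti \cite{FT}. They replace the principal components by the \emph{minimal triangulation}, which is the set of valuations of $K(X)$ induced by the components of the stable reduction. They prove that the least common multiple of its multiplicities divides $[L:K]$, with equality if it is prime to the residue characteristic. They also show that these valuations need not be principal components of the minimal model. Effective methods for wild stable reduction, based on a cover of the line or on a plane embedding, have been developed for covers whose degree is the residue characteristic (\cite{LM}, \cite{Ossen}) and for plane quartics \cite{SSW}.

The purpose of this paper is to determine $L$ for every curve, starting from a model with strict normal crossings. We reach the minimal triangulation by explicit blow-ups over the original base, we recognize it by an intersection number, and we read off $L$ from completed local rings. The construction does not refer to the stable model, although our proofs use its existence.

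\subsection{Notation} The following is fixed unless we say otherwise.

$R=$ a complete discrete valuation ring with uniformizer $\pi$, and $S=\Spec(R)$.

$K=$ its fraction field, and $v=$ the valuation on $\overline K$ with $v(\pi)=1$.

$k=$ its residue field, assumed to be separably closed.

$p=$ the characteristic exponent of $k$.

$X=$ a smooth, projective, geometrically connected $K$-curve of genus $g\geq2$.

$L=$ the minimal extension above, and $G=\Gal(L/K)$.

$\cY=$ the stable model of $X_L$, and $Y=$ its special fiber.

For a finite extension $K'/K$ we write $R'$, $k'$ and $e$ for the valuation ring, the residue field and the ramification index. Then $k'/k$ is purely inseparable and $[K':K]=e[k':k]$. If $K'/K$ is Galois, its group has a normal Sylow $p$-subgroup with cyclic quotient.

\subsection{Models of $X$}\label{models}
A \emph{model} is a flat projective $S$-scheme with generic fiber $X$. Its \emph{components} are the irreducible components of its special fiber. A component $E$ of a normal model defines a discrete valuation of $K(X)$, and we identify components that define the same valuation. The multiplicity of $E$ is $m_E=\Ord_E(\pi)$. If the center of $E$ on a regular model is a closed point, then $E$ appears after blowing up its center finitely many times (\cite{Liubook}, Theorem 8.3.26).

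An \emph{SNC-model} is a regular model whose reduced special fiber has strict normal crossings. A closed point of its special fiber is a \emph{node} if it lies on two components, and is \emph{free} otherwise. Blowing up a closed point gives another SNC-model.

In proofs we often choose an \emph{auxiliary model}. This is a regular semi-stable model $\cV$ of $X_{K'}$ with smooth components, where $K'\supset L$ is finite Galois over $K$, which dominates $\cY$ and the finitely many other models under discussion. It exists because every model is dominated by a semi-stable one after a finite separable extension (\cite{Liu}, Theorem 2.3). The dual graph of $\cV$ arises from that of $Y$ by subdividing edges and attaching trees. As $k'$ is separably closed, every non-empty open subset of a component of $\cV$ meets the closure $\overline P$ of some $P\in X(K')$.

\subsection{The main result}\label{statement}
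We need three notions, all defined over $R$.

For a model $\cX$, let $\cW_n(\cX)$ be the sheaf of rank one generated by the Wronskians of $n+1$ local functions. Let $\delta(\cX)$ be the supremum of the valuations of the Jacobian ideal of $\cX/S$ at the closed points of $X$ (Section \ref{wronskians}).

The \emph{constant field} $K_E$ of a component $E$ of an SNC-model is the separable closure of $K$ in the fraction field of the completed local ring at a free point of $E$. If $k$ is algebraically closed and $m_E$ is prime to $p$, it is $K(\pi^{1/m_E})$.

On an SNC-model $\cZ$, the line bundles $\cW_j(\cZ)^{\vee\vee}$, divided by $j(j+1)/2$, converge to a $\mathbb Q$-divisor class. A component is \emph{distinguished} if the nef part of this class has positive degree on it (Section \ref{distinguished}). On the model constructed below, one explicit value of $j$ decides this.

Finally, we put
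\begin{equation}\label{N}
N=(26g)^3 \ \text{ if $k$ is algebraically closed}, \qquad N=(9g)^{6g} \ \text{ otherwise}.
\end{equation}

\begin{thm}\label{main}
Let $\cX$ be an SNC-model of $X$, for instance the minimal one, and let $n\geq 2\delta(\cX)N^2$ be a positive integer. Construct $\cZ\to\cX$ in two steps.
\begin{enumerate}
\item[(a)] Blow up the closed points where the image of the pullback of $\cW_n(\cX)$ is not invertible, until there are none.
\item[(b)] Blow up the nodes where the sum of the two multiplicities is at most $N$, until there are none.
\end{enumerate}
Let $\mu$ be the least common multiple of the multiplicities of the distinguished components of $\cZ$. Then the following holds.
\begin{enumerate}
\item $L$ is the Galois closure of the compositum of the constant fields of the distinguished components of $\cZ$.
\item $\cY$ is obtained from the normalization of $\cZ$ in $L(X)$ by contracting the components that do not lie over distinguished ones.
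\item $[L:K]$ is $\mu$ times a power of $p$. If $k$ is algebraically closed, the exponent of $G$ divides $\mu$, so that $[L:K]=\mu$ whenever the wild inertia group is cyclic.
\item There are at most $2g-2$ distinguished components. If $k$ is algebraically closed, each of them satisfies $[K_E:K]\leq m_E\leq(26g)^3$.
\end{enumerate}
\end{thm}

The exponent $3$ in (4) is optimal (Remark \ref{cubic sharp}). So is the linear growth of $n$ with $\delta(\cX)$, in the sense of Proposition \ref{sharp}. In particular, no $n$ depending only on $g$ and $p$ will do. We have not tried to optimize the numerical constants, and we do not claim that the construction is practical.

The blow-up of $\cW_n(\cX)$ is the relative form of Yasuda's higher Nash blow-up \cite{Yasuda}. The idea that Wronskians of high order see the stable reduction comes from Amini's equidistribution theorem for Weierstrass points, proved in residue characteristic zero \cite{Amini}. We do not use that theorem. Working with all local Wronskians at once gives an estimate that is effective in every characteristic.

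\subsection{Overview}
The paper is arranged as follows.

$\bullet$ In Section 2, we study a normalized base change above a free point, and define constant fields.

$\bullet$ In Section 3, we express $L$ through the components that come from $\cY$.

$\bullet$ In Section 4, we bound the multiplicities of these components.

$\bullet$ In Section 5, we estimate the valuation of $\cW_n$ at a point of $X$, and compute its limit by intersection theory.

$\bullet$ In Section 6, we identify the distinguished components.

$\bullet$ In Section 7, we prove Theorem \ref{main}, extend it to strictly henselian rings, and show that the order of the Wronskians cannot be bounded.

\section{Local computations}

\subsection{Setup}
Let $\cZ$ be an SNC-model, and let $\xi$ be a free point on the component $E$. The ring $A=\widehat{\cO}_{\cZ,\xi}$ is strictly henselian. It has regular parameters $u,z$ such that $\pi=cu^{m_E}$ for a unit $c$. Let $F=\Frac(A)$, and let $K_\xi$ be the separable closure of $K$ in $F$. Since $A$ is normal, $K_\xi\subset A[1/\pi]$.

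Let $K'/K$ be finite Galois, let $\cZ'$ be the normalization of $\cZ\otimes_RR'$, and let $\xi'\in\cZ'$ lie over $\xi$. By excellence, $A'=\widehat{\cO}_{\cZ',\xi'}$ is a factor of the normalization of $A\otimes_RR'$ (\cite{EGA}, 7.8.3). Thus $A'$ is the integral closure of $A$ in $F'=FK'$, and $H=\Gal(F'/F)$ is the stabilizer of $\xi'$ in $\Gal(K'/K)$. Moreover, $A'[1/u]$ is \'etale over $A[1/u]$, and $K'^H=K'\cap K_\xi$ inside $F'$.

\subsection{One branch}
For a component $E'$ of $\cZ'$, let $I_{E'}\subset\Gal(K'/K)$ be its inertia group. It consists of the elements that restrict to the identity on $E'$. The use of $p$-groups in the next proof follows an idea of Raynaud \cite{Raynaud}.

\begin{lemma}\label{branch}
Exactly one component $E'$ of $\cZ'$ passes through $\xi'$, and $H=I_{E'}$.
\end{lemma}
\begin{pf}
Let $\Pi$ be the Sylow $p$-subgroup of $H$. Then $F'^{\Pi}=F(\pi^{1/d})$ for some $d$ prime to $p$. The unit $c$ is a $d$-th power in $A$, so this field is $F(u^{1/d'})$, where $d'=d/\gcd(d,m_E)$. Hence $A_1=A'^{\Pi}=A[u^{1/d'}]$ is regular. It has a single prime over $(u)$, with the same residue field as $(u)$.

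Let $\mathfrak q$ be a prime of $A'$ over $(u)$, and let $I$ be its inertia group in $\Pi$. Suppose that $I\neq\Pi$. As $\Pi$ is a $p$-group, $I$ and all its conjugates lie in a proper normal subgroup $\Pi'$. Then $A'^{\Pi'}$ is \'etale over $A_1$ in codimension one, hence \'etale by Zariski--Nagata purity. This is impossible, because $A_1$ is strictly henselian.

So $I=\Pi$. It follows that $\mathfrak q$ is the only prime of $A'$ over $(u)$, and that its residue field is purely inseparable over that of $(u)$. Therefore only one component $E'$ passes through $\xi'$, and $H$ acts trivially on it. Conversely, $I_{E'}$ fixes $\xi'$.
\end{pf}

\subsection{Constant fields}

\begin{prop}\label{constants}
The extension $K_\xi/K$ is finite, and up to isomorphism it depends only on $E$. Denote it by $K_E$.
\begin{enumerate}
\item $K_E$ embeds in $K(P)$ for every closed point $P\in X$ that specializes to a free point of $E$.
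\item If $K'/K$ is finite Galois and contains $K_E$, then $K_E\cong K'^{I_{E'}}$ for every component $E'$ of $\cZ'$ over $E$.
\item $[K_E:K]$ and $m_E$ have the same prime-to-$p$ part. If $k$ is algebraically closed, $[K_E:K]$ divides $m_E$.
\end{enumerate}
\end{prop}
\begin{pf}
A point $P$ specializing to $\xi$ gives a $K$-homomorphism $A[1/\pi]\to K(P)$, which is injective on $K_\xi$. In the same way $K_\xi$ embeds in $\Frac(A/(z))$, which has degree $m_E[k(\xi):k]$ over $K$. On the other hand, if $d$ is the prime-to-$p$ part of $m_E$, then $\pi=cu^{m_E}$ is a $d$-th power in $A$. This gives finiteness, (1) and (3) for $K_\xi$.

Lemma \ref{branch} gives (2) for $K_\xi$, since the components over $E$ are conjugate. The description in (2) involves only the valuation $E$, so $K_\xi$ is independent of $\xi$ and $\cZ$.
\end{pf}

In the language of \cite{FT}, $K_E$ is the field of constants of the formal fiber at $\xi$. If $k$ is algebraically closed, it is a subfield of the Eisenstein extension of degree $m_E$ defined by any curve transversal to $E$ at a free point.

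\section{Stable components}

\subsection{The Galois action}
The following is well known (\cite{Liubook}, Theorem 10.4.44, for algebraically closed $k$). We include a proof that covers imperfect residue fields.

\begin{prop}\label{minimal}
The extension $L$ exists, and $G$ acts faithfully on $Y$.
\end{prop}
\begin{pf}
Let $K'/K$ be finite Galois and such that $X_{K'}$ has a stable model $\cY'$. Let $H$ be the kernel of the action of $\Gal(K'/K)$ on the special fiber. If $X$ has stable reduction over a subfield $K''$, then $\Gal(K'/K'')\subset H$, since the Galois group acts trivially on $k'$. It remains to see that $X$ has stable reduction over $K'^H$.

Choose an affine \'etale neighborhood $U\to\overline{\mathcal M}_g$ of the point given by the special fiber of $\cY'$. The group $H$ acts on the \'etale $R'$-scheme $U\times_{\overline{\mathcal M}_g}\Spec(R')$, trivially on its closed fiber. A point of that fiber lifts to a unique section, which is therefore equivariant. The resulting map $\Spec(R')\to U$ factors through $\Spec(R'^H)$. So $\cY'$, with its $H$-action, is the base change of a stable curve over $R'^H$.
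\end{pf}

\begin{dfn}
A \emph{stable component} of $X$ is the restriction to $K(X)$ of the valuation of a component of $\cY$.
\end{dfn}

The stable components are the components of $\cY/G$, and there are at most $2g-2$ of them. They form the minimal triangulation of \cite{FT}. For a component $D$ of $\cY$, let $G_D\subset G$ be its stabilizer and $I_D\lhd G_D$ its inertia group. Proposition \ref{minimal} says that $\bigcap_DI_D=1$.

Let $k_E$ be the algebraic closure of $k$ in the function field of $E$. The components of $\cY$ are geometrically integral over the residue field $k_L$ of $L$. So if $E$ is stable, then $k_E\subset k_L$, and $m_E$ divides the ramification index of $L/K$. Hence
\begin{equation}\label{divides}
m_E[k_E:k] \ \text{ divides } \ [L:K].
\end{equation}

\subsection{The field $L$ and its degree}

\begin{prop}\label{field}
If the component $D$ of $\cY$ lies over $E$, then $K_E\cong L^{I_D}$. Consequently $L$ is the Galois closure of the compositum of the $K_E$, for $E$ stable.
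\end{prop}
\begin{pf}
Let $K'$ be a finite Galois extension containing $L$ and $K_E$. The inertia group of the component $D\otimes_{k_L}k'$ of $\cY\otimes R'$ is the inverse image of $I_D$. Now apply Proposition \ref{constants} (2), and use that $\bigcap_DI_D=1$.
\end{pf}

\begin{prop}\label{degree}
Let $\mu$ be the least common multiple of the multiplicities of the stable components. Then $[L:K]/\mu$ is a power of $p$. If $k$ is algebraically closed, the exponent of $G$ divides $\mu$.
\end{prop}
\begin{pf}
By (\ref{divides}), $\mu$ divides $|G|$. Let $\ell\neq p$ be a prime. By Propositions \ref{constants} and \ref{field}, $m_E$ and $[G:I_D]$ have the same $\ell$-part. So we must find $D$ with $\ell\nmid|I_D|$.

Suppose there is none, and let $\Sigma_D$ be the set of elements of order $\ell$ in $G_D$. The Sylow $\ell$-subgroups of $G_D$ are cyclic, so its subgroups of order $\ell$ are all conjugate. One of them lies in the normal subgroup $I_D$, and hence $\emptyset\neq\Sigma_D\subset I_D$. If $D'$ meets $D$, then $I_D\subset G_{D'}$, so $\Sigma_D\subset\Sigma_{D'}$. Since $Y$ is connected, $\Sigma_D$ is independent of $D$. This contradicts $\bigcap_DI_D=1$.

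Now let $k$ be algebraically closed, and let $\Pi$ be the Sylow $p$-subgroup of $G$. It remains to show that $\mu$ kills $\Pi$. As $\Pi$ is normal, its orbits on $G/I_D$ all have the same size. This size is a power of $p$ dividing $[G:I_D]$, and hence $m_E$. For $\sigma\in\Pi$ it follows that $\sigma^\mu$ acts trivially on every $G/I_D$. So $\sigma^\mu=1$.
\end{pf}

\section{Multiplicities of stable components}

\subsection{Automorphisms}
We use the following consequence of \cite{Nakajima}, Theorem 1. A $p$-group of automorphisms of a smooth projective curve of genus $h\geq2$ in characteristic $p$ has order at most $8h^2$. The same bound holds for $h=1$ if the group fixes a point.

\begin{lemma}\label{index}
Let $D$ be a component of $\cY$ whose normalization has genus $h$ and has $\nu$ points over nodes of $Y$. Then $[G:I_D]$ is at most
$$672\,gh(h-1) \ \text{ if } h\geq2,\qquad 48g \ \text{ if } h=1,\qquad 12g(\nu-2) \ \text{ if } h=0.$$
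In particular $[L:K]\leq(9g)^{6g}$.
\end{lemma}
\begin{pf}
Let $o=[G:G_D]$ and $H=G_D/I_D$. We have $oh\leq g$ and $o(2h-2+\nu)\leq2g-2$. The group $H$ is the semi-direct product of a $p$-group and a cyclic group of order prime to $p$.

If $h\geq2$, the Hurwitz bound applies to the cyclic group, so $|H|\leq8h^2\cdot84(h-1)$. If $h=1$, then $|H|\leq24\nu$. If $h=0$, then $H$ fixes a geometric point of $\mathbb P^1$, since it is cyclic or its normal $p$-subgroup has a unique fixed point. It acts freely on ordered pairs of distinct other points, so $|H|\leq\nu(\nu-1)\leq6(\nu-2)^2$.

This gives the three bounds. All are at most $(9g)^3$, and $|G|\leq\prod_D[G:I_D]$.
\end{pf}

In the rest of this section $k$ is algebraically closed.

\subsection{Chains}
We need the following standard estimate.

\begin{lemma}\label{chains}
Let $E$ be a component of genus $h$ of the minimal SNC-model of $X$. Then $m_E\leq168(g-1)$. If $h\geq2$, then $m_E\leq(g-1)/(h-1)$.
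\end{lemma}
\begin{pf}
Let $h_E$ be the genus of $E$ and $\nu_E$ its number of nodes. Adjunction gives $\sum m_E(2h_E-2+\nu_E)=2g-2$. So principal components exist, and the other components form chains attached to them. By minimality, the curves in a chain have self-intersection at most $-2$, with one exception. The exception is a single $(-1)$-curve meeting a principal component twice, and it has twice the multiplicity of that component.

Along any other chain the multiplicities form a convex sequence, so they are bounded by those of the adjacent principal components. If a chain is attached only at one end, to $E$, they decrease strictly and are all divisible by the last one. The last one is thus $m_E/d$ for an integer $d\geq2$.

For $E$ principal put $\epsilon_E=2h_E-2+\sum(1-1/d)$. The sum runs over the nodes of $E$, with $d=\infty$ if the node does not begin such a terminal chain. Then $\sum m_E\epsilon_E=2g-2$. If there is only one principal component, then $\epsilon_E>0$. Otherwise each has a node with $d=\infty$. Then $\epsilon_E\geq0$, with equality only if $h_E=0$ and the values of $d$ are $2,2,\infty$.

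If $\epsilon_E>0$, then $\epsilon_E\geq1/42$, so $m_E\leq84(g-1)$. If $\epsilon_E=0$, two neighbors of $E$ have multiplicity $m_E/2$. So $m_E$ divides the multiplicities in the third direction, up to and including the next principal component $E'$. We have $\epsilon_{E'}>0$, since otherwise $2g-2=0$. This proves the first bound. The second follows from $\epsilon_E\geq2h-2$.
\end{pf}

\subsection{The cubic bound}

\begin{thm}\label{cubic}
If $k$ is algebraically closed, every stable component has multiplicity at most $(26g)^3$.
\end{thm}
\begin{pf}
For a component $D$ of $\cY$, put $M_D=L^{I_D}$. Let $\cX_D$ be the minimal SNC-model of $X_{M_D}$, and let $E_D$ be the restriction of $D$ to $M_D(X)$. Call $D$ \emph{visible} if $E_D$ is a component of $\cX_D$. Let $\cZ_D$ be obtained from $\cX_D$ by blowing up the center of $E_D$ until $E_D$ appears. Fix an auxiliary model $\cV$ dominating all the $\cZ_D$.

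For a component $C$ of $\cV$ and a field $K\subset M\subset L$, let $m(C/M)$ be the multiplicity, over $M$, of the restriction of $C$ to $M(X)$. If $M\subset M'$, then $[M':M]\,m(C/M')/m(C/M)$ is a ramification index in $M'(X)/M(X)$. Hence
\begin{equation}\label{tower}
m(C/M')\leq m(C/M),\qquad m(C/M)\ \text{ divides }\ [M':M]\,m(C/M').
\end{equation}

On $\cV$, the curve $D$ is the only component over $E_D$, and $D\to E_D$ is purely inseparable. So it is bijective, and the two curves have the same genus. If $D$ is visible, then (\ref{tower}) and Lemmas \ref{index} and \ref{chains} give
$$m(D/K)\leq[G:I_D]\,m(D/M_D)\leq4032\,g^3.$$

Suppose that $D$ is not visible. Then $E_D$ is a projective line with at most two nodes on $\cZ_D$. So $D$ is rational, and it has $\nu\geq3$ points over nodes of $Y$. At least $\nu-2$ of them map to free points of $E_D$. Let $y$ be one of these, with image $\zeta$, and let $T$ be the union of the components of $\cV$ that map to $\zeta$. It contains the second component through $y$. Any component that meets $T$ and is not in $T$ maps onto $E_D$. So it is $D$, and it meets $T$ only in $y$. We conclude:

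\smallskip
$(*)$ The node $y$ is separating, and all components of $\cV$ beyond it have as center on $\cZ_D$ a free point of $E_D$.
\smallskip

The parts of $Y$ beyond these nodes are disjoint. Choose $y$ so that the part $Y_1$ beyond it has arithmetic genus $g_1\leq g/(\nu-2)$. By passing to an end of the tree of separating nodes, we find a component $D_1$ of $Y_1$ that carries only one separating node $y_1$ of $Y$, with $D$ on the other side of $y_1$.

We claim that some component $C$ of $\cV$ beyond $y$ lies over a component of $\cX_{D_1}$. If $D_1$ is visible, take $C=D_1$. If not, $(*)$ applies to $D_1$, necessarily at $y_1$. So no component on the far side of $y_1$, as seen from $D_1$, lies over a component of $\cX_{D_1}$. Any component $C$ over a component of $\cX_{D_1}$ therefore lies beyond $y$.

Put $q=m(D/M_D)$. The constant field of $E_D$ is $M_D$ by Proposition \ref{field}, so $q$ is a power of $p$. By $(*)$, $q$ divides $m(C/M_D)$. Let $\Pi$ be the Sylow $p$-subgroup of $I_D$, and let $H=\Pi\cap I_{D_1}$. From (\ref{tower}) we get
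$$q\leq[\Pi:H]\,m(C/L^H)\leq[\Pi:H]\,m(C/M_{D_1}).$$
The group $\Pi$ preserves $Y_1$, and the stabilizer of $D_1$ fixes $y_1$. Thus $[\Pi:H]=o_1r$, where $o_1$ is the size of the $\Pi$-orbit of $D_1$, and $r$ is the order of a $p$-group acting faithfully on $D_1$ and fixing $y_1$. Let $h_1$ and $\nu_1$ be the invariants of $D_1$ from Lemma \ref{index}.

If $h_1\geq1$, then $D_1$ is visible and $o_1r\leq8g_1h_1$. Moreover $h_1\,m(C/M_{D_1})\leq168g$ by Lemma \ref{chains}. If $h_1=0$, the $p$-group acts freely outside $y_1$, so $r\leq\nu_1-1$. Since $o_1(\nu_1-2)\leq2g_1-1$, we get $o_1r\leq4g_1$, while $m(C/M_{D_1})\leq168g$. In both cases
$$q\leq1344\,g_1g\leq1344\,g^2/(\nu-2).$$
By Lemma \ref{index}, $m(D/K)\leq12g(\nu-2)\,q\leq16128\,g^3<(26g)^3$.
\end{pf}

\begin{rmk}\label{cubic sharp}
The exponent $3$ cannot be lowered in any positive characteristic. Let $q$ be a large power of $p$, and let $C/k$ be the curve $y^p-y=x^{q+1}$, of genus $g=(p-1)q/2$. The substitutions $x\mapsto\zeta x+a$, with $\zeta^{(p-1)(q+1)}=1$ and $a^{q^2}+a=0$, lift to $C$. So the stabilizer $H$ of the point at infinity has order at least $p(p-1)q^2(q+1)>8g^3/p$. Let $L$ be the completion of $k(C)$ at that point, and put $K=L^H$ and $X=(C\otimes_kL)/H$. Then $L/K$ is the minimal extension for $X$. The unique stable component has constant field $L$, and hence multiplicity $|H|$.
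\end{rmk}

For arbitrary $k$, Theorem \ref{cubic}, Lemma \ref{index} and (\ref{divides}) show that the number $N$ of (\ref{N}) satisfies
\begin{equation}\label{bound}
m_E[k_E:k]\leq N\quad\text{for every stable component } E.
\end{equation}
This is the only property of $N$ that we shall use.

\section{Wronskians}\label{wronskians}

\subsection{Setup}
In this section $\cX$ is a model that is a local complete intersection over $S$. Every regular model is of this kind. The Jacobian ideal $\mathcal J$ is the first Fitting ideal of $\Omega^1_{\cX/S}$. It contains a power of $\pi$. So the supremum $\delta=\delta(\cX)$ of its valuations $v(\mathcal J(P))$, over the closed points $P$ of $X$, is finite.

Put $s_n=n(n+1)/2$. Let $t$ be a separating element of $K(X)$, with Hasse derivatives $D_t^{(j)}$. The Wronskian of $h_0,\dots,h_n\in K(X)$ is
$$\det\big(D_t^{(j)}h_i\big)_{0\leq i,j\leq n}\,(dt)^{\otimes s_n}.$$
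It is independent of $t$.

\begin{dfn}
$\cW_n=\cW_n(\cX)$ is the $\cO_{\cX}$-module of rational sections of $\omega_X^{\otimes s_n}$ generated by the Wronskians of local sections of $\cO_{\cX}$.
\end{dfn}

It is the image of the $(n+1)$-st exterior power of the sheaf of principal parts of order $n$ of $\cX/S$. So it is coherent, and it restricts to $\omega_X^{\otimes s_n}$ on $X$. On an affine chart it is generated by the Wronskians of the monomials of degree at most $n$ in the coordinates. If $\cZ$ dominates $\cX$, we write $\cW_n\cO_{\cZ}$ for the $\cO_{\cZ}$-module that it generates.

Fix a non-zero rational differential $\eta$ on $X$. Let $P\in X(K')$ be neither a zero nor a pole of $\eta$, and let $\xi\in\cX$ be its specialization. We put
$$w_n(P)=\min\big\{v\big((W/\eta^{\otimes s_n})(P)\big): W\in\cW_{n,\xi}\big\}.$$

\subsection{Leading coefficients}
Let $A=\cO_{\cX,\xi}\otimes_RR'$. This is a Gorenstein local domain of dimension two. Let $\fp^{(j)}\subset A$ be the ideal of functions that vanish to order at least $j$ at $P$, and write $\fp=\fp^{(1)}$. Then $A/\fp=R'$.

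Choose a local parameter $t$ at $P$ with $dt=\eta$ at $P$. For a rational function $h$ of order at least $j$ at $P$, put $c_j(h)=(h/t^j)(P)$. The map $c_j$ identifies $\fp^{(j)}/\fp^{(j+1)}$ with a fractional ideal of $R'$. Let $h_j\in\fp^{(j)}$ represent a generator, and put $\lambda_j=v(c_j(h_j))$. We take $h_0=1$.

The functions $h_0,\dots,h_n$ form an $R'$-basis of $A/\fp^{(n+1)}$, and this module is spanned by the image of $\cO_{\cX,\xi}$. The value of a Wronskian at $P$ is the determinant of the Taylor coefficients. Therefore
\begin{equation}\label{sum}
w_n(P)=\lambda_1+\dots+\lambda_n.
\end{equation}

The second inequality below plays the role that subadditivity of multiplier ideals \cite{DEL} plays in complex geometry.

\begin{lemma}\label{additive}
For all $i,j\geq0$ we have
$$\lambda_{i+j}\leq\lambda_i+\lambda_j\qquad\text{and}\qquad\lambda_{i+j+1}\geq\lambda_i+\lambda_j+\lambda_1-\delta.$$
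\end{lemma}
\begin{pf}
The first inequality follows by considering $h_ih_j$. For the second, let $F=\Frac(A)$. We first find $\theta\in F$ with a simple pole at $P$ such that
$$\theta\fp\subset A,\qquad v(c_{-1}(\theta))\leq\delta-\lambda_1.$$
Present $A$ as a localization of $R'[x_1,\dots,x_r]/(f_1,\dots,f_{r-1})$, where the $x_b$ generate $\fp$. Write $f_a=\sum_bf_{ab}x_b$. At $P$, the matrix $(f_{ab})$ is the Jacobian matrix, of rank $r-1$. Its kernel over $F$ is thus a line. This line contains $(x_b)$ and the vector $(M_b)$ of signed maximal minors, so $M_b=\theta x_b$ for some $\theta\in F$. Now $\min_bv(M_b(P))\leq\delta$ and $\min_bv(c_1(x_b))=\lambda_1$. So $\theta$ is as required.

As $A/\fp^{(i)}$ is free over $R'$, the module $\fp^{(i)}$ has depth two. Since $A$ is Gorenstein, $\mathrm{Ext}^1_A(\fp^{(i)},A)=0$. Consider the $A$-linear map
$$\fp^{(i)}\to\fp^{(i)}/\fp^{(i+1)}\cong A/\fp\to F/A,\qquad h_i\mapsto\theta.$$
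It lifts to a map $\fp^{(i)}\to F$, which is multiplication by some $f\in F$. Then $f\fp^{(i+1)}\subset A$ and $fh_i-\theta\in A$. Hence $f$ has a pole of order $i+1$ at $P$, and
$$v(c_{-i-1}(f))\leq\delta-\lambda_1-\lambda_i.$$
The product $fh_{i+j+1}$ lies in $\fp^{(j)}$, so $\lambda_j\leq\lambda_{i+j+1}+\delta-\lambda_1-\lambda_i$.
\end{pf}

\begin{prop}\label{estimate}
The limit $\kappa(P)=\lim_j\lambda_j/j$ exists, and for all $n\geq1$
$$0\leq\frac{w_n(P)}{s_n}-\kappa(P)\leq\frac{2\delta}{n+1}.$$
\end{prop}
\begin{pf}
By subadditivity, $\lambda_j/j$ tends to its infimum $\kappa\geq-\infty$. Iterating the second inequality gives $\lambda_{r(j+1)}\geq r(\lambda_j+\lambda_1-\delta)$ for all $r$. So $\kappa$ is finite, and
$$(j+1)\kappa\geq\lambda_j+\lambda_1-\delta\geq\lambda_j+\kappa-\delta.$$
Thus $0\leq\lambda_j-j\kappa\leq\delta$. Now sum over $j$ and use (\ref{sum}).
\end{pf}

\subsection{The limit}\label{the limit}
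Let $\cV/R'$ be an auxiliary model dominating $\cX$. Intersection numbers on $\cV$ are computed over $k'$. We shall use the maximum principle in the following form.

\begin{lemma}\label{max}
Let $T$ be a proper subset of the set of components of $\cV$. Let $V=\sum b_CC$ be a vertical $\mathbb Q$-divisor with $V\cdot C\geq0$ for all $C\in T$. Then every $b_C$ with $C\in T$ is at most the largest $b_B$ such that $B\notin T$ and $B$ meets a member of $T$.
\end{lemma}
\begin{pf}
The special fiber is reduced, so $V\cdot C=\sum_{C'\neq C}(b_{C'}-b_C)\,C\cdot C'$. If the maximum over $T$ and its neighbors is attained at $C\in T$, it is therefore attained at all neighbors of $C$. The special fiber is connected, and the result follows.
\end{pf}

Let $\Ord_C(\eta)$ be the order along $C$ of $\eta$, as a section of $\omega_{\cV/R'}$. Let $a_C$ be its order as a section of the pullback of the dualizing sheaf of $\cY$. Since $\cY\otimes R'$ has only rational double points,
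\begin{equation}\label{discrepancy}
a_C\leq\Ord_C(\eta),\quad\text{with equality if $C$ dominates a component of $\cY$.}
\end{equation}

Let $\mathcal E$ be the set of components contracted by $\phi:\cV\to\cX\otimes R'$. The intersection form on $\mathcal E$ is negative definite. So for $P\in X(K')$ there is a unique $\mathbb Q$-divisor $\Gamma_P$ supported on $\mathcal E$ such that $(\overline P+\Gamma_P)\cdot C=0$ for all $C\in\mathcal E$. It is effective, and it is supported in the fiber $\Phi$ of $\phi$ over the specialization of $P$. The next result identifies $\kappa(P)$ with a Robin constant in the sense of capacity theory \cite{Rumely}.

\begin{prop}\label{robin}
Suppose that $\overline P$ meets the component $B$ of $\cV$, and is disjoint from the closure of the zeros and poles of $\eta$ on $X_{K'}$. Then
$$e\,\kappa(P)=\Gamma_P\cdot\overline P-\Ord_B(\eta).$$
\end{prop}
\begin{pf}
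If $t_0$ is a local equation of $\overline P$, then $dt_0$ generates $\omega_{\cV/R'}$ along $\overline P$. We may therefore take $t=\alpha t_0$, where $\alpha\in K'$ and $e\,v(\alpha)=\Ord_B(\eta)$. For $h$ of order exactly $j$ at $P$, this gives
\begin{equation}\label{leading}
e\,v(c_j(h))=(\Div(h)-j\overline P)\cdot\overline P-j\,\Ord_B(\eta).
\end{equation}

Near $\Phi$, write $\Div(h_j)=j\overline P+V+H$. Here $V$ is supported in $\Phi$, and $H$ is effective and contains neither $\overline P$ nor a curve in $\Phi$. For every curve $C\subset\Phi$ we have $(j\Gamma_P-V)\cdot C=H\cdot C\geq0$. So $V\geq j\Gamma_P$ by Lemma \ref{max}. Now (\ref{leading}) gives $e\,\kappa(P)\geq\Gamma_P\cdot\overline P-\Ord_B(\eta)$.

Conversely, choose $Z\geq0$ supported on $\mathcal E$ with $Z\cdot C<0$ for all $C\in\mathcal E$. For rational $\varepsilon>0$, the divisor $-(\overline P+\Gamma_P+\varepsilon Z)$ is $\phi$-ample. So for large and divisible $j$, the ideal sheaf of $j(\overline P+\Gamma_P+\varepsilon Z)$ is generated by its sections over $\Spec(A)$. Let $h$ be a section that generates it at the closed point of $\overline P$. Then $h$ lies in the normalization of $A$, and so $\pi^ch\in A$ for some $c$ independent of $j$. By (\ref{leading}),
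$$e\lambda_j\leq ec+j\big((\Gamma_P+\varepsilon Z)\cdot\overline P-\Ord_B(\eta)\big).$$
Divide by $j$, and let $j\to\infty$ and then $\varepsilon\to0$.
\end{pf}

\section{Distinguished components}\label{distinguished}

\subsection{The Wronskian divisor}
Let $\cZ$ be an SNC-model. Intersection numbers on $\cZ$ are computed over $k$. We view $\eta^{\otimes s_j}$ as a rational section of the line bundle $\cW_j(\cZ)^{\vee\vee}$, and let $\Delta_j$ be its divisor divided by $s_j$. Another choice of $\eta$ changes all the $\Delta_j$ by the same principal divisor.

\begin{lemma}\label{Delta}
The $\Delta_j$ converge to a $\mathbb Q$-divisor $\Delta$, and
$$0\leq\Delta-\Delta_j\leq\frac{2\delta(\cZ)}{j+1}\,\cZ_k.$$
If the component $B$ of an auxiliary model lies over $E$, then the coefficient of $E$ in $\Delta$ is $m_E\Ord_B(\eta)/e$.
\end{lemma}
\begin{pf}
The horizontal part of $\Delta_j$ is the closure of the divisor of $\eta$ on $X$. Apply Section \ref{wronskians} to the model $\cZ$, and to a point $P$ specializing to a general point of $B$. The coefficient of $E$ in $\Delta_j$ is $-m_Ew_j(P)/s_j$. Also $\Gamma_P=0$, since $\overline P$ meets no contracted component. Now use Propositions \ref{estimate} and \ref{robin}.
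\end{pf}

The change of canonical divisors under wild base change is described in \cite{Waeterschoot} by means of the different. The point of Lemma \ref{Delta} is that $\Delta$ is computed over $R$.

Consider the $\mathbb R$-divisors $\Delta-V$, with $V$ vertical and effective, that have non-negative degree on every component. There are such divisors, because $\Delta$ has degree $2g-2>0$ on $X$. They form a closed set, which is stable under taking the maximum coefficient by coefficient. So there is a largest one, the \emph{nef part} $\Delta^+$. This is the positive part of the Zariski decomposition relative to $S$. We define $\Delta_j^+$ in the same way.

\begin{dfn}
A component $E$ of $\cZ$ is \emph{distinguished} if $\Delta^+\cdot E>0$.
\end{dfn}

\subsection{Comparison with the stable model}

\begin{prop}\label{selection}
Suppose that every stable component of $X$ is a component of $\cZ$. Then the normalization $\cZ_L$ of $\cZ$ in $L(X)$ dominates $\cY$, and
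$$m_E\,\Delta^+\cdot E=\sum_D\deg(\omega_Y|_D),$$
where $D$ runs over the components of $\cY$ that lie over $E$. In particular, $E$ is distinguished if and only if it is stable. For every positive integer $j\geq4\delta(\cZ)m_E^2|E^2|$, the number above is the integer nearest to $m_E\,\Delta_j^+\cdot E$.
\end{prop}
\begin{pf}
Consider the closure of the graph of $\cZ_L\dashrightarrow\cY$. A curve contracted by its projection to $\cZ_L$ would give a component of $\cY$ whose center on $\cZ$ is a closed point. So this projection is finite and birational, hence an isomorphism.

The divisor of $\eta$ on $\cY$ is $G$-invariant. Its pullback to $\cZ_L$ is therefore the pullback of a $\mathbb Q$-divisor $\Theta$ on $\cZ=\cZ_L/G$. Let $\psi:\cV\to\cZ$ be an auxiliary model, and let $B$ run over its components above $E$. Each has ramification index $e/m_E$ over $E$, so $\sum_B[k(B):k(E)]=m_E[k':k]$. The projection formula gives
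$$m_E\,\Theta\cdot E=\sum_B\psi^*\Theta\cdot B=\sum_D\deg(\omega_Y|_D).$$
This is positive if $E$ is stable, and zero otherwise.

The coefficient of $E$ in $\Theta$ is $m_Ea_B/e$. By (\ref{discrepancy}) and Lemma \ref{Delta}, $\Delta-\Theta$ is effective and supported on the components that are not stable. Hence $\Theta\leq\Delta^+\leq\Delta$, and $V=\Delta^+-\Theta$ is effective and supported on these components as well. Then $0\leq\Delta^+\cdot V=V^2$. As the support of $V$ is not the whole fiber, $V=0$.

Finally, put $\varepsilon=2\delta(\cZ)/(j+1)$. Taking nef parts is monotone, and commutes with adding multiples of $\cZ_k$. So $0\leq\Delta^+-\Delta_j^+\leq\varepsilon\cZ_k$ by Lemma \ref{Delta}. Since $\cZ_k\cdot E=0$, we get $|m_E(\Delta^+-\Delta_j^+)\cdot E|\leq\varepsilon m_E^2|E^2|<1/2$.
\end{pf}

\section{Determining the minimal extension}

\subsection{Free points}
An SNC-model has infinitely many free points, and any one of them might be the center of a stable component. The following proposition reduces this to an explicit finite set.

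\begin{prop}\label{key}
Let $\cX$ be a model that is a local complete intersection, and let $n\geq2\delta(\cX)N^2$ be a positive integer. Let $\cZ$ be an SNC-model dominating $\cX$, and let $\zeta$ be a free point of $\cZ$ at which $\cW_n(\cX)\cO_{\cZ}$ is invertible. Then $\zeta$ is not the center of a stable component.
\end{prop}
\begin{pf}
Suppose that $\zeta$ is the center of the stable component $F$. Blowing up centers, we reach an SNC-model $\cZ_1\to\cZ$ with a closed point $\zeta_1$ whose blow-up has exceptional curve $F$. Let $\cV$ be an auxiliary model dominating $\cZ_1$, and let $D$ be a component of $\cV$ over $F$. It dominates a component of $\cY$.

Let $\zeta'$ be the image of $D$ in the normalization of $\cZ\otimes R'$, and let $T$ be the set of components of $\cV$ that map to $\zeta'$. By Lemma \ref{branch}, only one component $B\notin T$ meets a member of $T$. It lies over the component $E$ of $\cZ$ through $\zeta$.

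Choose $\eta$ so that the closure of its zeros and poles on $X$ avoids $\zeta$. Let $U$ be a small neighborhood of $\zeta$. On $U$, the sheaf $\cW_n\cO_{\cZ}$ is generated by $u^a\eta^{\otimes s_n}$, where $u$ is an equation of $E$ and $a\in\mathbb Z$. So $w_n=a/m_E$ at all points specializing into $U$. Choose $P,Q\in X(K')$ specializing into $U$, such that $\overline P$ meets $D$ and $\overline Q$ meets $B$. By Proposition \ref{estimate},
\begin{equation}\label{small}
\kappa(P)-\kappa(Q)\leq\frac{2\delta(\cX)}{n+1}<\frac1{N^2}.
\end{equation}
We shall show that this is impossible.

Let $\Gamma=\sum_{C\in T}\gamma_CC$ be defined by $(\overline P+\Gamma)\cdot C=0$ for all $C\in T$. Lemma \ref{max}, applied to $-\Gamma$ on $T$ and to $\Gamma$ on $T-\{D\}$, gives $0\leq\gamma_C\leq\gamma_D$. The divisor $\overline P+\Gamma$ has degree zero on every component other than $B$. So it has the same degree as $\overline Q$ on every component. As $T\subset\mathcal E$, it follows that $\Gamma_P=\Gamma+\Gamma_Q$. Moreover $\Gamma_Q\cdot\Gamma=-\overline Q\cdot\Gamma=0$, and hence $\Gamma_Q\cdot\overline P=\Gamma_Q\cdot\overline Q$. Therefore
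$$\Gamma_P\cdot\overline P=\gamma_D+\Gamma_Q\cdot\overline Q.$$

The dualizing sheaf of $\cY$ is ample, and the horizontal part of the divisor of $\eta$ avoids $T$. So $\sum a_CC$ has non-negative degree on the members of $T$. Lemma \ref{max} and (\ref{discrepancy}) give $\Ord_D(\eta)=a_D\leq a_B\leq\Ord_B(\eta)$. By Proposition \ref{robin},
\begin{equation}\label{large}
\kappa(P)-\kappa(Q)\geq\gamma_D/e.
\end{equation}

It remains to bound $\gamma_D$ from below. Let $h$ be a regular parameter at $\zeta_1$ that is transversal to the components through $\zeta_1$. Then $\Ord_F(h)=1$. Near $\zeta_1$, the equation $h=0$ defines the closure of a closed point of $X$ of degree
$$\dim_k\cO_{\cZ_1,\zeta_1}/(h,\pi)=m_F[k_F:k]\leq N,$$
where we have used (\ref{bound}). Let $H$ be the horizontal divisor on $\cV$ obtained from this point by base change. Let $T_1\subset T$ consist of the members that map to $\zeta_1$, and let $V\geq0$ be the part of $\Div(h)$ supported on $T_1$. A component outside $T_1$ that meets a member of $T_1$ dominates a component of $\cZ_1$ through $\zeta_1$, so $h$ has order zero along it. Hence $V\cdot C=-H\cdot C$ for $C\in T_1$, while $V\cdot C\geq0$ for $C\notin T_1$. The coefficient of $D$ in $V$ is $e/m_F$. We obtain
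$$\frac e{m_F}=V\cdot\overline P=-V\cdot\Gamma\leq\sum_{C\in T_1}\gamma_C\,H\cdot C\leq\gamma_DN.$$
So $\gamma_D/e\geq1/N^2$, and (\ref{large}) contradicts (\ref{small}).
\end{pf}

\subsection{An explicit extension}
Let $\cZ\to\cX$ be constructed as in Theorem \ref{main}. Step (a) ends because an ideal on a regular surface becomes invertible after finitely many such blow-ups (cf.~\cite{Liubook}, Theorem 9.2.7). Step (b) ends because blowing up a node replaces it by two nodes with larger sums of multiplicities.

\begin{thm}\label{explicit}
The distinguished components of $\cZ$ are exactly the stable components of $X$. For each of them, choose a closed point $P_E\in X$ that specializes to a free point of $E$. Then $X$ has stable reduction over the normal closure of the compositum of the fields $K(P_E)$.
\end{thm}
\begin{pf}
The sheaf $\cW_n(\cX)\cO_{\cZ}$ is invertible. So by Proposition \ref{key}, no stable component is centered at a free point of $\cZ$. A component centered at a node has multiplicity at least the sum of the two multiplicities there, which exceeds $N$. By (\ref{bound}) it is not stable.

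Hence every stable component is a component of $\cZ$, and Proposition \ref{selection} gives the first statement. The second follows from Propositions \ref{constants} (1) and \ref{field}.
\end{pf}

\subsection{Minimality}
We can now prove Theorem \ref{main}.

\begin{pf}
By Theorem \ref{explicit}, the distinguished components are the stable ones. Part (1) is then Proposition \ref{field}, part (2) follows from Proposition \ref{selection}, and part (3) is Proposition \ref{degree}. For the last assertion of (3), note that a group whose Sylow subgroups are cyclic has exponent equal to its order. Part (4) follows from Theorem \ref{cubic} and Proposition \ref{constants} (3).
\end{pf}

\begin{cor}
Theorem \ref{main} holds for every strictly henselian discrete valuation ring $R$.
\end{cor}
\begin{pf}
Base change to $\widehat R$ preserves SNC-models, their special fibers and their completed local rings. It commutes with the formation of Jacobian ideals, Wronskian sheaves and blow-ups. The finite separable extensions of $K$ and of $\widehat K$ correspond to each other. Finally, stable reduction can be tested after completion, since the minimal regular model commutes with it (\cite{Liubook}, Proposition 9.3.28).
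\end{pf}

\begin{rmk}
Suppose that $k$ is algebraically closed and that Saito's criterion holds. Then the stable components are among the principal components of the minimal SNC-model (\cite{Halle}, \cite{FT}), so no blow-up is needed. Their constant fields are $K(\pi^{1/m_E})$, and Theorem \ref{main} (1) becomes $L=K(\pi^{1/\mu})$. This is the extension found by Halle.
\end{rmk}

\subsection{The order of the Wronskians}
One might hope to choose $n$ in terms of $g$ alone, perhaps by using $\cW_1,\dots,\cW_n$ together. This is impossible, even for minimal SNC-models. The same example shows that the bound in Proposition \ref{key} must grow linearly with $\delta(\cX)$.

\begin{prop}\label{sharp}
Let $K=k((\pi))$, with $k$ algebraically closed of characteristic $p>0$. There is an integer $g\geq2$ with the following property. For every $a\geq2$ there are a curve $X/K$ of genus $g$, a local complete intersection model $\cX$ with $\delta(\cX)\leq p^2a$, and a closed point $\xi\in\cX$, such that
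\begin{enumerate}
\item near $\xi$, $\cX$ coincides with the minimal SNC-model, and $\xi$ is a free point;
\item $\xi$ is the center of a stable component;
\item $\cW_n(\cX)$ is invertible at $\xi$ for all $n\leq a$.
\end{enumerate}
\end{prop}
\begin{pf}
Fix a curve $C/k$ of genus two. By Riemann--Roch there is a function $f_0$ on $C$ with simple poles and with a zero $c$ of order exactly $p+1$. Put $f=f_0^{p-1}$, and let $X\to C_K$ be the cover
\begin{equation}\label{example}
x^p-\pi^{(p-1)a}x=\pi+\pi^{pa-1}f.
\end{equation}
With $y=x/\pi^a$ it reads $y^p-y=\pi^{1-pa}+\pi^{-1}f$. The poles of $f$ have order $p-1$. So $X$ is geometrically connected, and its genus does not depend on $a$.

Let $\cX\to C\times S$ be the finite cover given by (\ref{example}) away from the poles of $f$. Near the poles we use the \'etale coordinate $z=1/f_0$, put $x_1=zx$, and define $\cX$ by
$$x_1^p-\pi^{(p-1)a}z^{p-1}x_1=\pi z^p+\pi^{pa-1}z.$$
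On the first chart, the Jacobian ideal contains $\pi^{(p-1)a}$. On the second it is
$$\pi^{(p-1)a}\,\big(z^{p-1},\ z^{p-2}x_1-\pi^{a-1}\big).$$
If $v(z)\geq pa$, then $v(x_1)\geq a$, and the second element in the bracket has valuation $a-1$. Otherwise the first has valuation less than $p(p-1)a$. So $\delta(\cX)\leq p^2a$.

Along the special fiber of the first chart, (\ref{example}) says that $\pi$ is a unit times $x^p$. So this chart is regular, and its special fiber is $pE$, where $E$ is an open subset of $C$. Resolve $\cX$ outside this chart to obtain an SNC-model. The map to the minimal SNC-model contracts only rational curves, so it is an isomorphism on the chart. This gives (1) for the point $\xi$ over $c$.

Let $t$ be a local parameter at $c$, and let $m=p^2-1$. Adjoin to $K$ an $m$-th root of $\pi$ and a root $\alpha$ of $\alpha^p-\alpha=\pi^{1-pa}$. At the Gauss valuation for $t_1=t/\pi^{1/m}$, the cover reduces to $y_1^p-y_1=bt_1^m$, where $y_1=y-\alpha$ and $b\in k^*$. This curve has positive genus, so it is a component of the stable reduction. This gives (2).

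Finally, let $\tau(h)=\sum_{j\geq1}D_t^{(j)}(h)\,T^j$. The equation for $y$ gives
$$\tau(x)=-\pi^a\sum_{i\geq0}\big(\pi^{-1}\tau(f)\big)^{p^i}.$$
Only the terms with $p^i\leq j$ contribute to the coefficient of $T^j$. So $D_t^{(j)}(x)$ lies in $\cO_{\cX,\xi}$ for $j\leq a$, and these $D_t^{(j)}$ preserve $\cO_{\cX,\xi}$. Hence for $n\leq a$ the stalk $\cW_{n,\xi}$ is generated by $(dt)^{\otimes s_n}$, which is the Wronskian of $1,t,\dots,t^n$.
\end{pf}

\end{document}
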